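\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\op}[1]{\operatorname{#1}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Aut}{\op{Aut}}
\newcommand{\hAut}{\op{hAut}}
\newcommand{\Map}{\op{Map}}
\newcommand{\Cyc}{\op{Cyc}}
\newcommand{\Sym}{\op{Sym}}
\newcommand{\Emb}{\op{Emb}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\BSPL}{B\mathrm{SPL}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IF}{\mathbb{F}}
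\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}

\title{The stable homology of high-dimensional $1$-handlebodies\\ and the failure of homological stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the stable homology of the groups of PL homeomorphisms of the handlebodies $\natural^g S^1\times D^{d-1}$ in the concordance stable range. It is the homology of a free infinite loop space, with a summand for every freely indecomposable collection of cyclic subgroups of a free group. As an application we show that for $n\ge 7$ homological stability under connected sum with $S^1\times S^{n-1}$ fails in every positive degree, in the smooth, PL and topological categories.
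\end{abstract}

\section{Introduction}

One can often understand the characteristic classes of manifold bundles by attaching the same handle to the fibre many times and computing the limit. For handlebodies the known answers follow one pattern. In dimension three the homology stabilises by a theorem of Hatcher and Wahl \cite{HW10}, and Hatcher \cite{Hat12} announced that the limit is the homology of $Q_0(BSO(3)_+)$, where $Q=\Omega^\infty\Sigma^\infty$. For boundary connected sums of $S^p\times D^{p+1}$ with $p\ge4$ the homology stabilises by work of Perlmutter \cite{Per18}, recently extended to $p=3$ in \cite{Tri26}. For $p\ge4$ Botvinnik and Perlmutter \cite{BP17} identified the limit with the homology of $Q_0(BO(2p+1)\langle p\rangle_+)$.

These methods do not reach $1$-handles in high dimensions, because there the fundamental group grows with the genus. We treat this case and find that the pattern breaks.

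\begin{defn}
Let $V_g=V^d_g=\natural^gS^1\times D^{d-1}$, fix a disc $D\cong D^{d-1}$ in $\partial V_g$, and put
\[
W_g=W_g^{d-1}=\partial V_g\setminus\op{int}D\cong D^{d-1}\,\#\,(S^1\times S^{d-2})^{\#g}.
\]
For $\Cat\in\{\Diff,\PL,\Top\}$ we write $\Cat(V_g,D)$ and $\Cat_\partial(W_g)$ for the groups of automorphisms that fix a neighbourhood of $D$ and of $\partial W_g$, respectively. Extension by the identity defines \emph{stabilisation maps} from genus $g$ to genus $g+1$.
\end{defn}

The new classes are indexed by the following objects. By a \emph{graph} we mean a space with the homotopy type of a finite complex of dimension at most one.

\begin{defn}
For a graph $\Gamma$ let $\Cyc(\Gamma)\to\Gamma$ be the covering whose fibre at $x$ is the set of maximal infinite cyclic subgroups of $\pi_1(\Gamma,x)$. Its components are homotopy circles, one for each conjugacy class of such subgroups.

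A \emph{pattern} is a pair $(\Gamma,S)$, where $S$ is a finite set of components of $\Cyc(\Gamma)$. It is \emph{prime} if $\Gamma$ is connected, $S\neq\emptyset$, and there is no non-trivial splitting $\pi_1\Gamma=A*B$ in which each member of $S$ is conjugate into $A$ or into $B$.
\end{defn}

Let $\cH(-)\simeq\Omega\Wh^{\PL}(-)$ be the space of stable PL $h$-cobordisms, a functor from spaces to pointed spaces. For a pattern we abbreviate $\cH^S:=\bigwedge_{c\in S}\cH(c)$.

\begin{defn}
For a space $X$ we define
\[
Y(X):=\bigvee_{[\Gamma,S]\text{ prime}}\big(\Map(\Gamma,X)_+\wedge\cH^S\big)_{h\Aut(\Gamma,S)} .
\]
Here $\Aut(\Gamma,S)$ is the space of self-equivalences of $\Gamma$ that preserve $S$, and the homotopy orbits are pointed.
\end{defn}

\begin{mainthm}
If $d\ge\max(2k+8,3k+5)$, then for all $i\le k$
\[
\colim_{g\to\infty}H_i\big(B\PL(V^d_g,D);\IZ\big)\;\cong\;H_i\big(Q_0(\BSPL_+\vee Y(\BSPL));\IZ\big).
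\]
With coefficients in $\IZ[\frac12]$ the same holds for $B\Top(V_g^d,D)$.
\end{mainthm}

The summand $\BSPL_+$ is the one that the earlier results predict, and $Y(\BSPL)$ is new.

\begin{ex}
The circle is a prime pattern, with automorphism group $O(2)$. A compact connected surface of negative Euler characteristic with non-empty boundary is a prime pattern, where $S$ is the set of boundary circles. Its automorphism group is the extended mapping class group of the corresponding punctured surface. So all the unstable moduli spaces of punctured surfaces take part in the stable homology of $1$-handlebodies.
\end{ex}

The restriction on the degree only enters when we compare manifolds with polyhedra. For polyhedra we obtain a calculation in all degrees. Let $\cM_g(X)$ be the classifying space for PL fibrations whose fibres are pointed compact polyhedra homotopy equivalent to $\vee^gS^1$, equipped with a pointed map to $X$.

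\begin{theorem}[See \ref{thm:poly}]\label{thm:A}
For every simply connected pointed space $X$ there is an equivalence of spectra
\[
\Sigma^\infty_+\op{hocolim}_{g}\cM_g(X)\simeq\Sigma^\infty_+Q_0(X_+\vee Y(X)).
\]
\end{theorem}

This generalises Galatius' calculation of the stable homology of $\Aut(F_g)$ \cite{Gal11} and its version with a background space due to Randal-Williams \cite{RW18}. It uses both, together with the Farrell--Jones splitting of $\Wh^{\PL}(\vee^gS^1)$. The main step is Theorem~\ref{thm:rel}, which says that fixing a system of free factors does not change the stable homology of $\Aut(F_g)$. The closest earlier results are those for marked points by Hatcher and Vogtmann \cite{HV04}, for boundary circles by Hatcher and Wahl \cite{HW05}, and for polynomial coefficients by Djament and Vespa \cite{DV15}.

Prime patterns exist in every rank, so each handle contributes new classes. As an application we show that this already rules out homological stability, with no restriction on the degree and in all three categories.

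\begin{theorem}\label{thm:B}
Let $n\ge7$, $g\ge0$, $k\ge1$ and $\Cat\in\{\Diff,\PL,\Top\}$. Then neither of the stabilisation maps
\begin{align*}
H_k(B\Cat_\partial(W_g^n);\IZ)&\longrightarrow H_k(B\Cat_\partial(W_{g+1}^n);\IZ),\\
H_k(B\Cat(V_g^{n+1},D);\IZ)&\longrightarrow H_k(B\Cat(V_{g+1}^{n+1},D);\IZ)
\end{align*}
has finitely generated cokernel. The same is true for the mapping class groups.
\end{theorem}

Tillmann \cite{Til16} proved stability under connected sum with an arbitrary manifold for the subgroups of \emph{symmetric} diffeomorphisms. Theorem~\ref{thm:B} shows that this does not extend to the full diffeomorphism groups. It also shows that the three-dimensional theorem of \cite{HW10} has no high-dimensional analogue. A different kind of instability, for smooth $4$-manifolds and connected sum with $S^2\times S^2$, was found by Konno and Lin \cite{KL22}. For a single solid torus, infinite generation goes back to Hatcher and Wagoner \cite{HW73}, and it is studied in higher degrees in \cite{BRW24}.

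\begin{rem}
We compute the stable homology only for handlebodies, and only in the concordance stable range. We do not determine it in the smooth category, nor at the prime $2$ in the topological category.
\end{rem}

\subsection*{Structure of the paper}
Section~\ref{sec:rel} proves Theorem~\ref{thm:rel} on moduli spaces of relative graphs, by way of the Key-Lemma~\ref{lem:key}. Section~\ref{sec:poly} decomposes patterns into primes and deduces Theorem~\ref{thm:A}. Section~\ref{sec:hb} compares handlebodies with polyhedra and proves the Main Theorem. Section~\ref{sec:inst} contains the proof of Theorem~\ref{thm:B}.

From now on all limits, colimits and fibres of spaces and spectra are meant in the homotopical sense. The \emph{moduli space} of a class of objects is the $\infty$-groupoid that they form.

\section{Stable homology for relative graphs}\label{sec:rel}

Fix a simply connected pointed space $X$. Let $K$ be a pointed graph, not necessarily connected, with a pointed map to $X$.

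\begin{defn}
Let $\cG(K)$ be the moduli space of factorisations $K\to\Gamma\to X$ in which $\Gamma$ is connected and is equivalent under $K$ to a complex obtained from $K$ by attaching finitely many $0$- and $1$-cells. Let $s:\cG(K)\to\cG(K)$ attach a circle at the base point, with the constant map to $X$. A map that commutes with $s$ is a \emph{stable equivalence} if it induces an isomorphism on $H_*(-;\IZ)[s^{-1}]$.
\end{defn}

A stable equivalence induces an equivalence on the telescopes $\Sigma^\infty_+(-)[s^{-1}]$, as these spectra are connective. We have $\cG(*)=\coprod_g\cG_g$, where $\cG_g=\Map_*(\vee^gS^1,X)_{h\Aut(F_g)}$.

\begin{thm}\label{thm:rel}
The forgetful map $\varphi:\cG(K)\to\cG(*)$ is a stable equivalence.
\end{thm}

\subsection{Attaching edges}
We begin with finite sets $K$. For $X=*$ the next two lemmas also follow from \cite{HV04}.

\begin{lem}\label{lem:edge}
Let $x,y\in K$ and let $\delta$ be a path in $X$ between their images. Let $t:\cG(K)\to\cG(K)$ attach an edge from $x$ to $y$, mapped to $X$ by $\delta$. Then $t$ is a stable equivalence.
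\end{lem}
\begin{proof}
Let $C\to\cG(K)$ be the fibration whose fibre over $\Gamma$ consists of a path $\gamma$ in $\Gamma$ from $x$ to $y$, a homotopy from the image of $\gamma$ in $X$ to $\delta$, and a path $\gamma'$ in $\Gamma$ from $x$ to the base point. The fibres are non-empty because $\Gamma$ is connected and $X$ is simply connected. Hence the \v{C}ech nerve $C_\bullet$ realises to $\cG(K)$.

Both $s$ and $t$ enlarge $\Gamma$, so they lift to commuting self-maps of $C_\bullet$. On each level $C_p$ they are homotopic. To see this, use the first of the $p+1$ sets of data to slide the new edge along $\gamma$ into a loop at $x$, make that loop constant in $X$, and slide it along $\gamma'$. This is a natural equivalence under $\Gamma$, so it preserves all the data.

Now invert $s$ in the spectral sequence $H_q(C_p)\Rightarrow H_{p+q}(\cG(K))$. Then $t$ acts invertibly on the first page, and hence on the abutment.
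\end{proof}

\begin{lem}\label{lem:glue}
Theorem~\ref{thm:rel} holds when $K$ is a finite set. Moreover, let $L\to U\leftarrow L'$ be pointed maps over $X$, where $L,L'$ are finite sets and $U$ is a graph each of whose components meets the image of $L$. Then
\[
\cG(L)\to\cG(L'),\qquad\Gamma\mapsto\Gamma\cup_LU
\]
is a stable equivalence.
\end{lem}
\begin{proof}
Write $K=K'\amalg\{x\}$, where $K'$ contains the base point, and choose a path $\delta$ from the image of $x$ to the base point of $X$. The map $\varphi':\cG(K)\to\cG(K')$ that forgets $x$ has a section $\psi$, which uses $\delta$ to place $x$ at the base point. Let $t$ attach an edge from $x$ to the base point along $\delta$. Sliding $x$ along this edge shows that $\psi\varphi't\simeq t$. By Lemma~\ref{lem:edge} the map $\psi\varphi'$ is the identity on stable homology. The first claim follows by induction.

For the second claim we may now assume $L'=*$. Up to equivalence $U$ is obtained from $L$ by attaching edges with ends in $L$. So the map is a composite of maps as in Lemma~\ref{lem:edge}, followed by $\varphi$.
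\end{proof}

\subsection{A combinatorial model}
In this subsection and in Lemma~\ref{lem:key} we assume that $K$ is connected, and we put $P=\pi_1K$. The map $K\to X$ is null-homotopic, so we take it to be constant.

\begin{defn}
An object of $\cT_P$ is a finite connected combinatorial graph $T$ with a vertex $v$, all other vertices having valence at least three, together with a free $P$-set $E(T)$ whose orbits are identified with the half-edges at $v$.

A morphism is a pointed map $c:T\to T'$ that collapses a forest, together with an equivariant map $c^*:E(T')\to E(T)$ covering the following map of half-edges. A half-edge $h$ at $v'$ is sent to the first half-edge of the path that runs from $v$ through the forest and ends with $h$. By the valence condition $c^*$ is surjective.
\end{defn}

\begin{fact}\label{fact:spine}\
\begin{itemize}
\item[(i)] $|\cT_P|\simeq\coprod_{r\ge0}B\Aut(P*F_r\text{ rel }P)$.
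\item[(ii)] Let $L\neq\emptyset$ be a finite set. Consider the finite connected combinatorial graphs whose vertex set contains $L$ and whose other vertices have valence at least three, with the forest collapses that are injective on $L$. The classifying space of this category is the moduli space of connected graphs under $L$.
\end{itemize}
\end{fact}
\begin{proof}[Remark on the references]
Part (ii) is the contractibility of Outer space with marked points \cite{Hat95,HV04}. It is often stated with the points of $L$ as leaves, and sprouting a leaf at each marked vertex gives an adjunction between the two versions. Part (ii) includes (i) for $P=1$.

For $P\ne1$ put $G=P*F_r$. Consider the minimal $G$-trees without redundant vertices whose edge stabilisers are trivial and whose non-trivial vertex stabilisers are the conjugates of $P$. Ordered by collapse, they form the spine of a deformation space, which is contractible \cite[Theorem~6.1]{GL07}. By Bass--Serre theory the rank $r$ part of $\cT_P$ is the transport category for the action of $\Aut(G\text{ rel }P)$ on this poset. Here $T$ is the quotient graph and $E(T)$ is the set of edges at the vertex fixed by $P$.
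\end{proof}

Put $\Phi(T)=\Map_*(B\pi_1(T,v),X)$. This is a covariant functor on $\cT_P$, since collapses induce isomorphisms on $\pi_1$. If $\Gamma$ is the graph under $K$ that corresponds to $T$, then $\Gamma/K\simeq T$. The space of self-equivalences of $\Gamma$ under $K$ is the discrete group $\Aut(\pi_1\Gamma\text{ rel }P)$. Therefore
\[
\cG(K)\simeq\colim_{\cT_P}\Phi .
\]
We now record which of the edges at $v$ end at the same point of $K$.

\begin{defn}
Let $\Lambda$ be the category of free $P$-sets $L$ with finitely many orbits and a base element, with the pointed equivariant surjections. We identify the base orbit with $P$.

Let $\cJ$ be the category of triples $(T,L,\lambda)$, where $T\in\cT_P$, $L\in\Lambda$, and $\lambda:E(T)\to L$ is an equivariant map whose image contains $L\setminus P$. A morphism is a pair of morphisms $(c,f)$ with $\lambda'=f\lambda c^*$.
\end{defn}

\begin{lem}\label{lem:Ran}
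The space $|\Lambda|$ is contractible, and $\cG(K)\simeq\colim_{\cJ}\Phi$.
\end{lem}
\begin{proof}
The first claim is the argument of Beilinson and Drinfeld for the Ran space \cite[3.4.1]{BD04}. Every object maps to $P$, so $|\Lambda|$ is connected. The wedge $L\vee L'=L\cup_PL'$ makes it an $H$-space. The fold maps $L\vee L\to L$ show that $2a=a$ in all its homotopy groups.

The functor $\cJ\to\cT_P$ is an opfibration, and its fibre over $T$ has the initial object $E(T)\amalg P$. So it is cofinal.
\end{proof}

For any equivariant map $\lambda:E(T)\to L$ let $Z(T,L,\lambda)$ be the graph obtained from $T$ by replacing $v$ with the set $L/P$ and attaching the half-edges according to $\lambda$. It need not be connected. To \emph{discard} one of its components means to remove the edges of that component from $T$, together with its vertices outside $L/P$. The set $L$ is kept.

The component of the base orbit will carry all the stable homology. To show this we pass to a quotient category in which it is discarded. This use of a ``reduced'' category, whose fibres consist of the discarded components, follows the treatment of cospans in \cite{Ste22}.

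\begin{defn}
An object of the \emph{reduced category} $\cR$ is a triple $(T,L,\lambda)$ with $T\in\cT_P$, $L\in\Lambda$, and $\lambda:E(T)\to L\setminus P$ any equivariant map. We call the orbits outside the image of $\lambda$ \emph{idle}, and write $L_0\subset L/P$ for the pointed set of idle orbits.

For $f:L\to L'$ in $\Lambda$ let $T_f\subset T$ be the result of discarding all components of $Z(T,L',f\lambda)$ that contain the image of an idle orbit. A morphism $(T,L,\lambda)\to(T',L',\lambda')$ consists of such an $f$ and a morphism $c:T_f\to T'$ in $\cT_P$ with $\lambda'=f\lambda c^*$.
\end{defn}

The idle orbits of the target are exactly those that lie in the discarded components. Hence discarding in two stages agrees with discarding at once, and this defines the composition. The graph $T_f$ is a wedge summand of $T$, so restriction makes $\Phi$ a functor on $\cR$. Discarding the component of the base orbit defines a functor $\rho:\cJ\to\cR$.

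\begin{lem}\label{lem:Rcontr}
The space $\colim_\cR\Phi$ is contractible.
\end{lem}
\begin{proof}
Call this space $R$. Adding idle orbits defines a functor
\[
a:\cR\times\Lambda\to\cR,\qquad((T,L,\lambda),L')\mapsto(T,L\vee L',\lambda).
\]
It does not change $\Phi$, so it induces a map $R\times|\Lambda|\to R$. This map is the identity when $L'=P$. Let $u:\cR\to\Lambda$ be the forgetful functor and put $b=a\circ(\op{id},u)$. As $|\Lambda|$ is contractible, $b$ induces a map homotopic to the identity of $R$.

Let $i:\Lambda\to\cR$ equip $L$ with the one-point graph. Under the fold map $L\vee L\to L$ every orbit of $L$ is the image of an idle orbit of $b(T,L,\lambda)$, so every component is discarded. The fold maps therefore form a natural transformation $b\Rightarrow iu$. Since $\Phi\circ i=*$, the identity of $R$ factors through $|\Lambda|$ up to homotopy.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rel}}

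\begin{lem}[Key-Lemma]\label{lem:key}
For connected $K$ the map $j:\cG(*)\to\cG(K)$, $\Gamma\mapsto K\vee\Gamma$, is a stable equivalence.
\end{lem}
\begin{proof}
Let $r=(T_1,L,\lambda)\in\cR$. An object of the fibre $\rho^{-1}(r)$ is obtained by adding a connected graph $Z_0$ whose vertices in $L/P$ are exactly the idle orbits. The $P$-set over its half-edges is pulled back from $L$, and so it is no further datum. Thus $\rho^{-1}(r)$ is the category of Fact~\ref{fact:spine}(ii) for the set $L_0$. The graph $T$ is $(Z_0/L_0)\vee T_1$, and hence
\[
\colim_{\rho^{-1}(r)}\Phi\simeq\cG(L_0)\times\Phi(r).
\]

Now let $(f,c):r\to r'$ be a morphism, and let $U$ be the union of the components that it discards. We lift it to $\cJ$ by replacing $Z_0$ with $Z_0\cup_{L_0}U$ and applying $c$ to the rest. Any other morphism over $(f,c)$ with the same source is this lift followed by a unique collapse of the base component. So $\rho$ is pre-cofibred in the sense of \cite{Qui73}, and the left Kan extension of $\Phi$ along $\rho$ is computed on the fibres. The morphism $(f,c)$ induces
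\[
\cG(L_0)\times\Phi(r)\to\cG(L_0')\times\Phi(r'),\qquad(\Gamma,m)\mapsto(\Gamma\cup_{L_0}U,\,(f,c)_*m),
\]
where $U$ maps to $X$ by the restriction of $m$.

Let $\widetilde\cR\to\cR$ be the Grothendieck construction of $\Phi$. We have shown that $\cG(K)\simeq\colim_{\widetilde\cR}\cG(L_0)$. The map $s$ adds a loop to the base component, so it is an endomorphism of this diagram, and
\[
\Sigma^\infty_+\cG(K)[s^{-1}]\simeq\colim_{\widetilde\cR}\ \Sigma^\infty_+\cG(L_0)[s^{-1}].
\]
By Lemma~\ref{lem:glue} the diagram on the right sends every morphism to an equivalence. By Lemma~\ref{lem:Rcontr} its indexing category is weakly contractible. Hence each value maps to the colimit by an equivalence. At the object $i(P)$ this map is induced by $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rel}]
If $K$ is connected, then $\varphi j$ attaches finitely many loops. So the claim follows from Lemma~\ref{lem:edge} and the Key-Lemma.

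In general attach edges to $K$ to obtain a connected graph $K^+$ over $X$, and let $\psi:\cG(K^+)\to\cG(K)$ be the forgetful map. The composite of $\psi$ with the pushout map $\cG(K)\to\cG(K^+)$ is a stable equivalence by Lemma~\ref{lem:edge}. The composite $\varphi\psi$ is one by the connected case. So $\psi$ is bijective on stable homology, and then so is $\varphi$.
\end{proof}

\section{Stable homology for polyhedra}\label{sec:poly}

In this section we prove Theorem~\ref{thm:A}. It reads as follows.

\begin{thm}\label{thm:poly}
Let $X$ be simply connected. The colimit of the spectra $\Sigma^\infty_+\cM_g(X)$, along the maps $s$ that attach a circle, is equivalent to $\Sigma^\infty_+Q_0(X_+\vee Y(X))$.
\end{thm}

\subsection{Simple maps}
We recall what we need from \cite{WJR13}. A map of finite simplicial sets is \emph{simple} if its realisation has contractible point inverses. Simple maps are closed under composition and satisfy the gluing lemma.

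Let $\cC(A)$ be the category of finite simplicial sets containing $A$. The prefixes $s$ and $h$ restrict the morphisms to simple maps and to weak equivalences. The superscript $h$ restricts the objects to those $A'$ for which $A\subset A'$ is a weak equivalence. We put $\cH(A)=|s\cC^h(A)|$. This is a functor by pushout, and we extend it to infinite simplicial sets by filtered colimits.

\begin{fact}[\cite{Wal85}, {\cite[Chapters 1 and 3]{WJR13}}]\label{fact:WJR}\
\begin{itemize}
\item[(i)] The functor $\cH$ preserves weak equivalences and is naturally equivalent to $\Omega\Wh^{\PL}$. Gluing along $A$ makes $\cH(A)$ a grouplike $H$-space, whose group of components is the Whitehead group.
\item[(ii)] The map $|s\cC(\emptyset)|\to|h\cC(\emptyset)|\simeq\coprod_{[A]}B\hAut(A)$ has fibre $\cH(A)$ at $A$.
\item[(iii)] Via non-singular simplicial sets and geometric realisation, $|s\cC(\emptyset)|$ is equivalent to the classifying space of the simplicial category of PL Serre fibrations with compact polyhedral fibres and fibrewise simple PL maps.
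\end{itemize}
\end{fact}

\begin{rem}\label{rem:pointed}
We need (ii) and (iii) for pointed objects, that is for $\cC(*)$. Let $\iota:s\cC(*)\to h\cC(*)$ be the inclusion. The mapping cylinder deforms the comma category $(A\downarrow\iota)$ into $s\cC^h(A)$. For a weak equivalence $w:A'\to A$ the composite $w^*w_*:\cH(A')\to\cH(A')$ is translation by the mapping cylinder of $w$. By (i) the map $w^*$ is therefore an equivalence, and Quillen's Theorem~B \cite{Qui73} gives the pointed form of (ii).

It follows that $|s\cC(*)|$ is the pullback of $|s\cC(\emptyset)|$ along $\coprod B\hAut_*(A)\to\coprod B\hAut(A)$. So it is the total space of the universal fibration, and it classifies PL fibrations with a section. The functors in (iii) commute with attaching a fixed circle at the base point.
\end{rem}

The group $\Wh(F_g)$ vanishes, so exactly one component $\cM_g$ of $|s\cC(*)|$ lies over the component $B\Aut(F_g)$ of $|h\cC(*)|$. The space in Theorem~\ref{thm:A} is
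\[
\cM_g(X)=\cM_g\times_{B\Aut(F_g)}\cG_g .
\]

\begin{lem}\label{lem:section}
There is an equivalence $\cM_g(X)\simeq\colim_{\Gamma\in\cG_g}\cH(\Gamma)$ over $\cG_g$. It carries $s$ to the map induced by the inclusions $\Gamma\subset\Gamma\vee S^1$.
\end{lem}
\begin{proof}
By pullback it suffices to treat $X=*$. Consider $\cT_P$ for the trivial group $P=1$, and regard each $T\in\cT_1$ as a simplicial set by barycentric subdivision. Collapses of forests are then simple maps.

A morphism $(T,A)\to(T',A')$ in the Grothendieck construction of $T\mapsto s\cC^h(T)$ consists of a collapse $T\to T'$ and a simple map $A\cup_TT'\to A'$. The composite $A\to A\cup_TT'\to A'$ is simple. So $(T,A)\mapsto A$ is a functor to $s\cC(*)$, and it commutes with attaching a circle.

The weak equivalences $T\subset A$ show that this functor covers the map $|\cT_1|\to|h\cC(*)|$. By Fact~\ref{fact:spine} that map is an equivalence onto $\coprod_gB\Aut(F_g)$. On fibres the functor induces the identity of $\cH(T)$, by Remark~\ref{rem:pointed}.
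\end{proof}

\subsection{Decomposing into prime patterns}
The following splitting originates in the work of Farrell and Jones \cite{FJ86}. The cited theorem holds for all torsion-free hyperbolic groups.

\begin{fact}[{\cite[Theorem~1.3]{ELPUW18}}]\label{fact:FJ}
For a connected graph $\Gamma$ the map $\cH(\Cyc(\Gamma))\to\cH(\Gamma)$ is an equivalence.
\end{fact}

Let $\cG^{\rm pat}\to\cG(*)$ be the covering whose fibre over $\Gamma$ is the set of all patterns $S$ on $\Gamma$. Free factors are malnormal and closed under taking roots. So $\Cyc(\Gamma)\to\Cyc(\Gamma\vee S^1)$ is an equivalence onto a union of components, and $s$ lifts to $\cG^{\rm pat}$.

\begin{lem}\label{lem:split}
There is an equivalence
\[
\Sigma^\infty_+\coprod_g\cM_g(X)\simeq\colim_{(\Gamma,S)\in\cG^{\rm pat}}\Sigma^\infty\cH^S
\]
that preserves the rank and commutes with $s$.
\end{lem}
\begin{proof}
By its definition $\cH$ sends finite disjoint unions to products. Fact~\ref{fact:FJ} therefore identifies $\cH(\Gamma)$ with the restricted product of the spaces $\cH(c)$ over the components $c$ of $\Cyc(\Gamma)$. For a pointed space $A$ there is a natural splitting $\Sigma^\infty_+A\simeq\mathbb S\vee\Sigma^\infty A$ under $\mathbb S$. Multiplying out gives
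\[
\Sigma^\infty_+\cH(\Gamma)\simeq\bigvee_S\Sigma^\infty\cH^S .
\]
This is natural for equivalences and for the inclusions $\Gamma\subset\Gamma\vee S^1$. Now apply Lemma~\ref{lem:section}.
\end{proof}

Let $\cN$ be the moduli space of prime patterns with a map to $X$, so that $Y(X)$ is the pointed colimit of $\cH^S$ over $\cN$. Then $\Sym(\cN)=\coprod_{m\ge0}(\cN^m)_{h\Sigma_m}$ is the moduli space of patterns $(K,S)$ over $X$ all of whose components are prime.

\begin{lem}\label{lem:prime}
The map $\colim_{(K,S)\in\Sym(\cN)}\cG(K_+)\to\cG^{\rm pat}$ that sends $K_+\to\Gamma$ to the image of $S$ in $\Gamma$ is an equivalence.
\end{lem}
\begin{proof}
A map $K_+\to\Gamma$ defines a point of $\cG(K_+)$ exactly when the components of $K$ form a free factor system. This means that $\pi_1\Gamma=P_1*\dots*P_m*F_r$, where the $P_i$ are suitable conjugates of their fundamental groups. In that case $K\to\Gamma$ is equivalent to a covering. By malnormality the covering has no automorphisms, and $\Cyc(K)\to\Cyc(\Gamma)$ is an equivalence onto a union of components.

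The fibre over $(\Gamma,S)$ is therefore a set. Its elements are the free factor systems that carry $S$ and on each of whose factors the induced pattern is prime.

By \cite[Section~2.6]{BFH00} there is a unique smallest free factor system $\mathcal F$ that carries $S$. Its factors are prime by minimality. Let $\mathcal F'$ be another system with prime factors that carries $S$. By the Kurosh subgroup theorem $\mathcal F$ induces a free factor system on each factor of $\mathcal F'$. Primality forces it to consist of the whole factor, so $\mathcal F'=\mathcal F$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:poly}}
Lemmas~\ref{lem:split} and \ref{lem:prime} give the first of the following equivalences:
\begin{align*}
\Big(\Sigma^\infty_+\coprod_g\cM_g(X)\Big)[s^{-1}]
&\simeq\colim_{(K,S)\in\Sym(\cN)}\Sigma^\infty\cH^S\wedge\Sigma^\infty_+\cG(K_+)[s^{-1}]\\
&\simeq\Big(\colim_{(K,S)\in\Sym(\cN)}\Sigma^\infty\cH^S\Big)\wedge\Sigma^\infty_+\cG(*)[s^{-1}]\\
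&\simeq\Big(\bigvee_{m\ge0}\Sigma^\infty (Y(X)^{\wedge m})_{h\Sigma_m}\Big)\wedge\Sigma^\infty_+\cG(*)[s^{-1}].
\end{align*}
The second is induced by the forgetful maps $\varphi$, which are natural in $K$ and are stable equivalences by Theorem~\ref{thm:rel}. The third holds because smash products commute with colimits.

The space $\cH(S^1)$ is connected, and hence so is $Y(X)$. By the Snaith splitting \cite{Sna74,Kah78} the first factor is $\Sigma^\infty_+QY(X)$. All maps preserve the grading by the rank of $\Gamma$, in which $s$ has degree one. In degree zero we obtain
\[
\colim_g\Sigma^\infty_+\cM_g(X)\simeq\Sigma^\infty_+QY(X)\wedge\Sigma^\infty_+\colim_g\cG_g .
\]
Finally, there is a homology equivalence $\colim_g\cG_g\to Q_0(X_+)$ by \cite{Gal11} and \cite[Theorem~4.1]{RW18}. As $Q_0(X_+)\times QY(X)\simeq Q_0(X_+\vee Y(X))$, this completes the proof.\qed

\section{Stable homology for handlebodies}\label{sec:hb}

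From now on $X=\BSPL$ and $d=n+1\ge6$. The universal $V_g$-bundle over $B\PL(V_g,D)$ is a PL fibration, with a section given by the centre of $D$. Its vertical tangent microbundle is oriented and is trivialised along this section. These data define a map
\[
\mu:B\PL(V_g,D)\longrightarrow\cM_g(\BSPL).
\]

\begin{thm}\label{thm:compare}
The maps $\mu$ commute with stabilisation up to homotopy. If $n\ge\max(2k+7,3k+4)$, then $\mu$ is $(k+1)$-connected for every $g$.
\end{thm}

We use the following form of the stable parametrised $h$-cobordism theorem. The range is due to Igusa \cite{Igu88}. For its transfer to the PL category see \cite{BL77} and \cite[Section~1.4]{WJR13}.

\begin{fact}[\cite{WJR13}]\label{fact:hcob}
Let $H(M)$ be the space of PL $h$-cobordisms on a compact smoothable manifold $M$ of dimension at least $\max(2k+7,3k+4)$. The map $H(M)\to\cH(M)$ that passes to the underlying polyhedron is $(k+1)$-connected.
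\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
Write $V_{g+1}=V_g\cup_DA$, where $A$ is $D\times[0,1]$ with a $1$-handle attached. Collapsing $A$ gives a simple PL map $A\to D\vee S^1$ that is the identity on $D\times\{0\}$ and preserves base points. It extends to a simple map $V_{g+1}\to V_g\vee S^1$ that is equivariant for $\PL(V_g,D)$. Together with a framing of $A$ this gives the required homotopy.

Let $V'\subset V_g$ be the complement of an open collar of $W_g$. Let $\Emb$ be the space of PL embeddings $V'\to V_g\setminus W_g$ that are standard near $D$ and are homotopy equivalences. By shrinking $V_g$ into $V'$ we regard it as a grouplike monoid.

The complement of such an embedding is an $h$-cobordism on $W_g$, because $V'$ has a spine of codimension at least three. It is trivial since $\Wh(F_g)=0$. So by isotopy extension $\PL(V_g,D)\to\Emb$ is surjective on components, and its fibre is the concordance group of $W_g$. Delooping gives the top row of a map of fibre sequences
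\[
\begin{array}{ccccc}
H(W_g)&\longrightarrow&B\PL(V_g,D)&\longrightarrow&B\Emb\\
\downarrow&&\downarrow{\scriptstyle\mu}&&\downarrow\\
\cH(V_g)&\longrightarrow&\cM_g(\BSPL)&\longrightarrow&\cG_g .
\end{array}
\]

The left vertical map sends an $h$-cobordism $U$ to $V_g\cup_{W_g}U$. It is thus the composite $H(W_g)\to\cH(W_g)\to\cH(V_g)$. The first of these maps is $(k+1)$-connected by Fact~\ref{fact:hcob}. The inclusion $W_g\to V_g$ is $(n-1)$-connected and $A$-theory preserves the connectivity of such maps \cite{Wal85}, so the second is $(n-2)$-connected.

For the right vertical map, note that the map from $\Emb$ to the corresponding space of immersions is $(d-3)$-connected. For smooth maps this is general position applied to the one-dimensional spine, and smoothing theory \cite{Las76} transfers it to PL maps. By immersion theory \cite{HP64} the space of immersions is the space of tangential self-equivalences of $V_g$ relative to $D$. Its classifying space is $\Map_*(\vee^gS^1,\BSPL(d))_{h\Aut(F_g)}$. Since $\BSPL(d)\to\BSPL$ is $d$-connected, the right vertical map is $(d-2)$-connected.

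Both $n-2$ and $d-2$ exceed $k+1$, and the claim follows.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Theorem~\ref{thm:compare} the maps $\mu$ induce compatible isomorphisms on $H_i$ for $i\le k$. The PL statement then follows from Theorem~\ref{thm:poly}.

By triangulation theory \cite{KS77} the fibre of $B\PL(V_g,D)\to B\Top(V_g,D)$ is
\begin{equation}\label{eq:KS}
\Map_*(\vee^gS^1,K(\IZ/2,3))\simeq K(\IZ/2,2)^g .
\end{equation}
This space has the $\IZ[\frac12]$-homology of a point, which gives the topological statement.
\end{proof}

\section{An application: homological instability}\label{sec:inst}

Let $n\ge7$, $V_g=V_g^{n+1}$ and $W_g=W_g^n$. Write $O_g$ for the set of non-trivial elements of $F_g$ modulo automorphisms and inversion. We prove Theorem~\ref{thm:B} by constructing homomorphisms from the mapping class groups to $\IF_2[O_g]$. The Hatcher--Wagoner invariant provides them on concordances, and the point is to extend them to the whole group.

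\subsection{A homomorphism on the mapping class group}
Let $C^{\Cat}(M)$ be the group of concordances of $M$. We use the following classical calculations.

\begin{fact}[\cite{HW73}, {\cite[Sections 1--4]{Hat78}}]\label{fact:HW}\
\begin{itemize}
\item[(i)] Let $M$ be an orientable $1$-handlebody of dimension at least $7$, with fundamental group $\pi$. For each $\Cat$ there are isomorphisms
\[
\pi_0C^{\Cat}(M)\cong\pi_1\cH(M)\cong\IF_2[\text{non-trivial conjugacy classes in }\pi],
\]
natural for embeddings of codimension zero.
\item[(ii)] Let $M=S^1\times D^{n-1}$ and $\pi=\langle t\rangle$. An element of $\Top_\partial(M\times I)$, regarded as a concordance of $M$, has its class in the span of the elements $t^i+t^{-i}$.
\end{itemize}
\end{fact}

Every map of graphs is realised by an embedding of handlebodies of large dimension. So the second isomorphism in (i) is natural for all maps.

By Lemma~\ref{lem:section} the fibration $\cM_g\to B\Aut(F_g)$ has a section, so
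\[
\pi_1\cM_g\cong\pi_1\cH(\vee^gS^1)\rtimes\Aut(F_g).
\]
This group maps to the coinvariants of its first factor, and hence to $\IF_2[O_g]$. The fibre \eqref{eq:KS} is simply connected, so $\pi_0\PL(V_g,D)=\pi_0\Top(V_g,D)$.

\begin{defn}
Let $\theta_g:\pi_0\Top(V_g,D)\to\IF_2[O_g]$ be the composite of $\mu_*$ with the homomorphism just described.
\end{defn}

By Lemma~\ref{lem:section} and Theorem~\ref{thm:compare} the maps $\theta_g$ commute with stabilisation. They can be evaluated on concordances as follows. Represent $w\in F_g$ by an embedding of $M=S^1\times D^{n-1}$ into $W_g$. A concordance of $M$ acts on the part $M\times I$ of a collar of $W_g$, and it extends by the identity to $V_g$. The map of fibre sequences in the proof of Theorem~\ref{thm:compare} shows:
\begin{equation}\label{eq:theta}
\text{if the concordance has class }\textstyle\sum a_it^i,\text{ then }\theta_g\text{ takes the value }\sum a_i[w^i].
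\end{equation}

\begin{lem}\label{lem:descend}
The restriction map $\pi_0\Top(V_g,D)\to\pi_0\Top_\partial(W_g)$ is surjective, and $\theta_g$ factors through it.
\end{lem}
\begin{proof}
Let $N$ be $V_g$ or $V_g\times I$. We first show that every homeomorphism of $\partial N$ extends to $N$. It extends to a homotopy equivalence, because $N$ is aspherical and $\partial N\to N$ is an isomorphism on $\pi_1$. We have $\Wh(F_g)=0$, and the $L$-theory assembly map of $F_g$ is an equivalence \cite{Cap76}. So the topological structure set of $N$ relative to its boundary is a point, and the extension can be chosen to be a homeomorphism. For $N=V_g$ this proves surjectivity.

By isotopy extension the kernel is the image of $\pi_0\Top_\partial(V_g)$. Let $f\in\Top_\partial(V_g)$. The case $N=V_g\times I$ shows that $f$ is the top end of a concordance of $V_g$. By Fact~\ref{fact:HW}(i) the group $\pi_0C^{\Top}(V_g)$ is generated by concordances supported in solid tori of the form $M\times I$ considered above. Hence $f$ is isotopic to a product of elements of the groups $\Top_\partial(M\times I)$.

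By Fact~\ref{fact:HW}(ii) and \eqref{eq:theta}, the value of $\theta_g$ on such an element is a sum of terms $[w^i]+[w^{-i}]$. These vanish in $\IF_2[O_g]$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
Let $O'\subset O_{g+1}$ be the complement of the image of $O_g$. We claim that $O'$ is infinite. Consider
\[
w=x_1^2\cdots x_{g+1}^2\in F_{g+1}.
\]
If $w$ lay in a proper free factor, then the closed surface group $F_{g+1}/\langle\!\langle w\rangle\!\rangle$ would have $\IZ$ as a free factor. This is impossible, as that group is finite or one-ended. Free factors are closed under taking roots, so all the classes $[w^j]$ with $j\ge1$ lie in $O'$. They are distinct, because automorphisms and inversion preserve the largest $m$ for which an element is an $m$-th power.

Let $G_g$ be $\Cat(V_g,D)$, or $\Cat_\partial(W_g)$, or the group of components of one of these. By Lemma~\ref{lem:descend}, the map $\theta_{g+1}$ and the projection to $\IF_2[O']$ define a homomorphism $G_{g+1}\to\IF_2[O']$. It is trivial on the image of $G_g$. For $k\ge1$ we therefore obtain a map
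\begin{equation}\label{eq:coker}
\op{coker}\big(H_k(BG_g;\IZ)\to H_k(BG_{g+1};\IZ)\big)\longrightarrow H_k(B\IF_2[O'];\IF_2).
\end{equation}

Choose distinct elements $[w_1],\dots,[w_k]\in O'$ and represent them by disjoint solid tori in $W_{g+1}$. On each solid torus choose a $\Cat$ concordance of class $t$, using Fact~\ref{fact:HW}(i). The resulting automorphisms of $V_{g+1}$ have disjoint supports. So they commute and define a map from the $k$-torus to $BG_{g+1}$.

By \eqref{eq:theta} the map \eqref{eq:coker} sends the fundamental class of this torus to the Pontryagin product $[w_1]\cdots[w_k]$. These products, indexed by the $k$-element subsets of $O'$, are linearly independent by the K\"unneth theorem. Thus \eqref{eq:coker} has infinite-dimensional image, and its source is not finitely generated.\qed

\end{document}
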